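\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\mathrm{e}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\Bog}{\mathrm{Bog}}
\newcommand{\ring}{\mathrm{ring}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Excitation spectrum in the thermodynamic limit]{Continuity of the
excitation spectrum and vanishing of the critical velocity of interacting
Bosons in the thermodynamic limit}
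\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lower edge of the energy-momentum spectrum of a homogeneous Bose
gas in dimension $d\geq2$, with the interaction and the density fixed and the
volume tending to infinity. We prove that this edge has a modulus of continuity
independent of the volume, linear for small momenta and sublinear for large
ones. Neither the interaction nor the density has to be small. This decides two
parts of a conjecture of Cornean, Derezi\'nski and Zi\'n: the limiting edge is
continuous, as conjectured, but Landau's critical velocity is zero. At weak
coupling we also prove that the Bogoliubov curve is an upper bound for the edge,
up to a small relative error, in boxes of arbitrary size.
\end{abstract}
\maketitle

\section{Introduction and main results}

Landau \cite{La} explained superfluidity by the shape of the energy-momentum
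spectrum: if every excitation of momentum $k$ costs an energy of at least
$c|k|$, then a flow slower than $c$ cannot decay. The Bogoliubov approximation
\cite{Bo} produces a spectrum of this shape. Derezi\'nski and Napi\'orkowski
\cite{DN} justified the approximation in a limit where the volume grows and the
coupling constant tends to zero, and they named the thermodynamic limit at fixed
coupling as the real aim. The present paper works in that limit. We show that
the lower edge of the spectrum is Lipschitz continuous and grows sublinearly, so
that Landau's inequality fails for every $c>0$.

Throughout, $d\geq2$ and the 2-body potential is a real even function
$v\in C^2(\rr^d)$ such that, for some $\alpha>0$,
\begin{equation}\label{decay}
|v(x)|+|\nabla v(x)|+(1+|x|)^2|\nabla^2v(x)|\leq C(1+|x|)^{-d-2\alpha}.
\end{equation}
We also assume that $v$ is {\em superstable} \cite{Ru}. With
$w(x):=(1+|x|)^{-d-\alpha}$, this means that there are $a,b>0$ such that all
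finite configurations satisfy
\begin{equation}\label{super}
\sum_{1\leq i<j\leq n}v(x_i-x_j)\geq a\sum_{i,j=1}^nw(x_i-x_j)-bn .
\end{equation}
Put $\hat v(p):=\int v(x)\e^{-\i px}\d x$. Condition \eqref{super} holds if
$v\geq0$ and $v(0)>0$, and also if $\hat v\geq0$ and $\hat v(0)>0$.

The gas lives on the torus $\Lambda=\rr^d/L\zz^d$, $L\geq1$. For a function $f$
on $\rr^d$ we write $f^L(x):=\sum_{n\in\zz^d}f(x+Ln)$. The Hamiltonian and the
total momentum act on the symmetric space $\cH:=L^2_{\rm s}(\Lambda^N)$ by
\begin{equation}\label{ham}
H:=-\sum_{j=1}^N\Delta_j+\sum_{1\leq i<j\leq N}v^L(x_i-x_j),\qquad
P:=-\i\sum_{j=1}^N\nabla_j .
\end{equation}
The density is $\rho=N/L^d$ and the ground state energy is $E$. For
$p\in\frac{2\pi}{L}\zz^d$ the {\em infimum of the excitation spectrum}
$\epsilon_N^L(p)$ is the lowest eigenvalue of $H-E$ on the subspace $P=p$. The
ground state is positive and translation invariant, so $\epsilon_N^L(0)=0$.

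Cornean, Derezi\'nski and Zi\'n \cite{CDZ} define the thermodynamic limit of
this quantity, and the {\em critical velocity}, by
\begin{equation}\label{ies}
\epsilon^\rho(k):=\sup_{\delta>0}\ \liminf_{N\to\infty}\
\min_{|p-k|<\delta}\epsilon_N^L(p),\qquad
c_{\rm cr}:=\inf_{k\neq0}\frac{\epsilon^\rho(k)}{|k|},
\end{equation}
where $L=(N/\rho)^{1/d}$. The order of the operations matters. A Galilean boost
of the whole gas has an energy to momentum ratio of order $1/L$, but its
momentum is of order $L^{d-1}$, so \eqref{ies} does not see it. Conjecture 1.1
of \cite{CDZ} lists five properties of $\epsilon^\rho$ expected for a large
class of repulsive potentials. The first is that $\epsilon^\rho$ is continuous.
The third is Landau's criterion $c_{\rm cr}>0$.

We need three more objects. The first is the increasing concave function
\[
\phi(s):=\int_0^s(\e^d+t)^{-\frac1{d-1}}\log(\e^d+t)\,\d t
\ \asymp\
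\begin{cases}
s,&s\leq2,\\
s^{\frac{d-2}{d-1}}\log s,&s\geq2,\ d\geq3,\\
\log^2s,&s\geq2,\ d=2.
\end{cases}
\]
The second is the hydrodynamic energy of a vortex ring of momentum $k$, defined
through its radius $R$ by
\begin{equation}\label{ring}
|k|=2\pi\rho|B^{d-1}|R^{d-1},\qquad
E_\ring(k):=2\pi\rho|S^{d-2}|R^{d-2}\log R .
\end{equation}
Here $B^{d-1}$ is the unit ball of $\rr^{d-1}$ and $S^{d-2}$ is its boundary.
The third is the ground state energy per unit volume $\fe(\rho)$ in the
thermodynamic limit. It is convex \cite{Ru}, and it is affine on an interval of
densities when phases coexist there.

Our main result is the following.

\begin{thm}\label{main}
\begin{enumerate}
\item Let $A\geq1$. There exist $C$ and $L_0$ such that if $L\geq L_0$,
$A^{-1}\leq\rho\leq A$ and $|p|,|p'|\leq AL^{d-1}$, then
\begin{equation}\label{modulus}
|\epsilon_N^L(p)-\epsilon_N^L(p')|\leq C\phi(|p-p'|).
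\end{equation}
\item Let $d\geq3$ and suppose that $\fe$ is not affine in any neighborhood of
$\rho$. For every $\delta>0$ there exists $s$ such that if $|k|\geq s$ and
$p_L\to k$, then, at the fixed density $\rho$,
\[
\limsup_{N\to\infty}\epsilon_N^L(p_L)\leq(1+\delta)E_\ring(k).
\]
\end{enumerate}
\end{thm}

The constants in (1) depend only on $v$, $d$ and $A$. The function $E_\ring$
does not depend on the interaction at all. In three dimensions
$E_\ring(k)\sim\pi\sqrt{2\rho|k|}\,\log|k|$ for large $k$.

Our second result concerns the Hamiltonian of \cite{DN}, which is \eqref{ham}
with $v$ replaced by $v/\rho$. For it the Bogoliubov approximation predicts
\[
e_p:=|p|\sqrt{|p|^2+2\hat v(p)},\qquad
\epsilon_\Bog^L(p):=\inf\Big\{\sum_ie_{k_i}\ :\ k_i\in\tfrac{2\pi}L\zz^d,\
\sum_ik_i=p\Big\}.
\]
We write $\epsilon_\Bog$ for the same infimum over $k_i\in\rr^d$.

\begin{thm}\label{weak}
Let $v$ be a Schwartz function with $\hat v>0$, and let the interaction be
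$v/\rho$. For every $\delta>0$ there exists $\eta>0$ such that if
$\rho\geq\eta^{-1}$, $L\geq1$ and
$\epsilon_N^L(p)+\epsilon_\Bog^L(q)\leq\eta N$, then
\[
\epsilon_N^L(p+q)\leq\epsilon_N^L(p)+(1+\delta)\epsilon_\Bog^L(q).
\]
\end{thm}

Unlike in \cite{DN}, the density here does not have to grow with $L$. Both
theorems can therefore be passed to the thermodynamic limit.

\begin{cor}\label{coro}
\begin{enumerate}
\item For every $\rho>0$ the function $\epsilon^\rho$ is Lipschitz continuous.
Thus part (1) of Conjecture 1.1 of \cite{CDZ} is true.
\item For every $\rho>0$ we have $\epsilon^\rho(k)\leq C\phi(|k|)$, and hence
$c_{\rm cr}=0$. Thus part (3) of that conjecture is false for all potentials
considered here.
\item In the setting of Theorem \ref{weak}, for every $\delta>0$ and all
sufficiently large $\rho$ we have
$\epsilon^\rho(k)\leq(1+\delta)\epsilon_\Bog(k)$ for all $k\in\rr^d$.
\end{enumerate}
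\end{cor}

The corollary is proved in the Appendix. Conjecture 1.2 of \cite{CDZ} says that
$\epsilon^\rho(k)\to\epsilon_\Bog(k)$ as $\rho\to\infty$ in this setting, and
(3) is its upper bound half. By (2), the ratio
$\epsilon^\rho(k)/\epsilon_\Bog(k)$ cannot converge to $1$ uniformly in $k$.

\begin{remark}
\begin{enumerate}
\item We prove no positive lower bound on $\epsilon^\rho$, and we treat only the
lowest eigenvalue of each momentum. The other three parts of Conjecture 1.1
(convergence of $\epsilon_N^L$, a positive phonon velocity, subadditivity) and
the lower bound half of Conjecture 1.2 are not decided here. Our results are
compatible with Landau's inequality on bounded sets of momenta.
\item The proof of Theorem \ref{main} works for fermions, with or without spin.
One uses the Fermi sea as the trial state in Lemma \ref{apriori}, and a ground
state momentum $p_0$ in place of $0$. By \eqref{boost}, $|p_0|\leq CL^{d-1}$. In
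(2) one then assumes $p_L-p_0\to k$. Hence a Fermi gas with a potential as above
has neither a gap nor a positive critical velocity at fixed particle number;
compare the expectations formulated in \cite{DMN}.
\item The smoothness of $v$ is not needed for $c_{\rm cr}=0$. Given only the
conclusion of Lemma \ref{apriori}, Sections \ref{sec:ext} and \ref{sec:large}
produce an eigenvalue at most $C\phi(|k|)$ with momentum at a bounded distance
from $k$. This covers the Lennard-Jones potential and hard spheres below close
packing.
\end{enumerate}
\end{remark}

The Bogoliubov excitation spectrum was first derived by Seiringer \cite{S} in
the mean field limit. Later derivations include \cite{DN,LNSS,BBCS,BCS}. In all
of them the coupling or the density tends to zero as the system grows. In the
thermodynamic limit, a proof of condensation for dilute hard spheres appeared
recently in \cite{OA}, and corrections to the phonon velocity were computed in
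perturbation theory in \cite{DP}. The bound $\epsilon_N^L(q)\leq C|q|$ for small
$q$ is a classical consequence of the sum rules of the ground state
\cite{Pu,St}; bounds of this kind are reviewed in \cite{CDZ}. It gives
continuity at $k=0$ only.

The mechanism behind Corollary \ref{coro} (2) is known in physics. Feynman
\cite{F} argued that vortices lower the critical velocity, and proposed to
describe them by multiplying the ground state by a phase. Vortex rings of the
Gross-Pitaevskii equation were computed in \cite{JR} and constructed in
\cite{BOS}. Related rigorous arguments are Bloch's theorem on the absence of
equilibrium currents \cite{Bm,TK} and the objection to Landau's criterion based
on global boosts \cite{CDZ,Su}. What we add is a bound for the full many-body
Hamiltonian, at every prescribed momentum, with an error independent of the
volume.

The main difficulty is that very little is known about the eigenvectors of $H$.
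We use only their translation invariance and their energy per particle. For
small momentum transfers we apply the sum rules to excited states. They bound
the slope of $\epsilon_N^L$ at points where it is convex, and a maximum
principle extends the bound to all points. For large transfers we insert a
vortex ring into an arbitrary eigenvector. We do this in an extended space in
which the position of the vortex core is itself a quantum variable. The core can
then avoid the particles without changing their distribution. The factor that we
use resembles Laughlin's quasihole \cite{Lau}. A second maximum principle takes
care of the fact that the ring has no sharp momentum.

\section{Miscellanea}

From now on we write $\epsilon$ for $\epsilon_N^L$. Except in Section
\ref{sec:bog} we assume $A^{-1}\leq\rho\leq A$, and constants may depend on $v$,
$d$ and $A$. We write $X=(x_1,\dots,x_N)$ and $H=T+V$, where $T$ is the kinetic
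energy, and we set
\[
W(X):=\sum_{i,j=1}^Nw^L(x_i-x_j).
\]
For a normalized vector $\Phi$ we put
$\langle B\rangle_\Phi:=\langle\Phi|B\Phi\rangle$, and $\E$ denotes the
expectation with respect to $|\Phi(X)|^2\d X$. An {\em edge state} of momentum
$p$ is a normalized $\Phi$ with $P\Phi=p\Phi$ and
$H\Phi=(E+\epsilon(p))\Phi$.

\begin{lemma}\label{apriori}
If $\langle H\rangle_\Phi\leq E+N$, then $\langle T+W\rangle_\Phi\leq CN$.
\end{lemma}

\begin{proof}
Apply \eqref{super} to $M^d$ periodic copies of $X$, divide by $M^d$ and let
$M\to\infty$. This gives $V\geq aW-CN$. The constant trial function gives
$E\leq CN$.
\end{proof}

If $Y(X)$ is invariant under simultaneous translations of all particles, then
\begin{equation}\label{transl}
\int f(x_j)Y(X)\,\d X=L^{-d}\int_\Lambda f(x)\,\d x\int Y(X)\,\d X .
\end{equation}
When $\Phi$ is an eigenvector of $P$, the functions $|\Phi|^2$,
$|\nabla_j\Phi|^2$ and $\operatorname{Im}\overline\Phi\nabla_j\Phi$ have this
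invariance.

Multiplication by $\exp(\i q\sum_jx_j)$, $q\in\frac{2\pi}L\zz^d$, shifts $P$ by
$Nq$ and commutes with $H-P^2/N$. Therefore
\begin{equation}\label{boost}
\epsilon(p)-|p|^2/N\quad\hbox{is periodic with respect to }\tfrac{2\pi N}L\zz^d.
\end{equation}

Let $\cF$ be an auxiliary Hilbert space, and let $H$ and $P$ act on the first
factor of $\cH\otimes\cF$. On this space we still have
\begin{equation}\label{varia}
\epsilon(P)\leq H-E.
\end{equation}
Our trial vectors will be products $\Phi F\in\cH\otimes\cF$, where
$F:\Lambda^N\to\cF$ is symmetric and Lipschitz, and $\|F(X)\|=1$ for all $X$.
The next lemma controls their momentum.

\begin{lemma}\label{moment}
Let $P\Phi=p\Phi$, $k\in\rr^d$ and $1\leq r<s\leq2$. Put
$D(X):=\|((P-k)F)(X)\|$. Then
\[
\big\langle|P-p-k|^r\big\rangle_{\Phi F}\leq C_{r,s}(\E D^s)^{r/s}.
\]
\end{lemma}

\begin{proof}
Let $X+y$ denote the configuration translated by $y\in\rr^d$. The norm of
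$\e^{-\i yk}F(X+y)-F(X)$ is at most $2$, and at most
$|y|\int_0^1D(X+ty)\,\d t$. Since $|\Phi|^2$ is translation invariant,
\[
\big\|(\e^{\i y(P-p-k)}-1)\Phi F\big\|^2
=\E\big\|\e^{-\i yk}F(X+y)-F(X)\big\|^2\leq4\min\big(1,|y|^s\,\E D^s\big).
\]
Multiply by $|y|^{-d-r}$, integrate over $\rr^d$, and use
$\int|\e^{\i y\xi}-1|^2|y|^{-d-r}\d y=c|\xi|^r$.
\end{proof}

\section{Sum rules}

Let $q\in\frac{2\pi}L\zz^d\setminus\{0\}$. Write $p_j:=-\i\nabla_j$ and
\[
\varrho_q:=\sum_j\e^{\i qx_j},\qquad
u_q(x):=(1-\cos qx)\Big(\frac{q}{|q|}\cdot\nabla\Big)^2v(x).
\]
For an edge state $\Phi$ we define
\begin{equation}\label{omega}
\Omega_\Phi(q):=|q|^4+\frac{12}N\Big\langle\sum_j(qp_j)^2\Big\rangle_\Phi
+\frac4N\Big\langle\sum_{i<j}u_q^L(x_i-x_j)\Big\rangle_\Phi .
\end{equation}

\begin{lemma}\label{convex}
Let $\Phi$ be an edge state of momentum $p$, and suppose that
\begin{equation}\label{conv}
\epsilon(p)-\epsilon(p-q)\leq\epsilon(p+q)-\epsilon(p).
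\end{equation}
Then $\Omega_\Phi(q)\geq0$ and
$\epsilon(p+q)-\epsilon(p)\leq 2qp/N+\Omega_\Phi(q)^{1/2}$.
\end{lemma}

\begin{proof}
Since $v^L\in C^2$, the vectors $\Phi$ and $\varrho_{\pm q}\Phi$ belong to the
Sobolev space of order $4$. This justifies the computations below. Let
$\sigma_\pm$ be the spectral measure of $\pm(H-E-\epsilon(p))$ in the vector
$\varrho_{\pm q}\Phi$. Put $\sigma:=\sigma_+-\sigma_-$,
$M_n:=\int\lambda^n\d\sigma(\lambda)$ and
\[
J:=[H,\varrho_q]=\sum_j\e^{\i qx_j}(2qp_j+|q|^2).
\]
Because $\Phi$ is an eigenvector,
\begin{align*}
M_0&=\langle[\varrho_{-q},\varrho_q]\rangle_\Phi=0,&
M_1&=\langle[\varrho_{-q},J]\rangle_\Phi=2|q|^2N,\\
M_2&=\langle[J^\dagger,J]\rangle_\Phi=8|q|^2qp,&
M_3&=\langle[J^\dagger,[H,J]]\rangle_\Phi .
\end{align*}
To find $M_3$ we compute, using $\sum_j\nabla_jV=0$ in the second line,
\begin{align*}
[J^\dagger,[T,J]]&=\sum_j\big((2qp_j+|q|^2)^3-(2qp_j-|q|^2)^3\big)
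=2|q|^2\sum_j\big(|q|^4+12(qp_j)^2\big),\\
[J^\dagger,[V,J]]&=4\sum_{i,j}\e^{\i q(x_j-x_i)}(q\nabla_i)(q\nabla_j)V
=8|q|^2\sum_{i<j}u_q^L(x_i-x_j).
\end{align*}
Thus $M_3=\Omega_\Phi(q)M_1$ and $M_2=2\gamma M_1$, where $\gamma:=2qp/N$.

Let $D:=\epsilon(p+q)-\epsilon(p)$. The vector $\varrho_{\pm q}\Phi$ has
momentum $p\pm q$. Hence $\sigma_+$ is supported in $[D,\infty[$ and, by
\eqref{conv}, $\sigma_-$ is supported in $]-\infty,D]$. Consequently
$(\lambda-D)\,\d\sigma(\lambda)$ is a positive measure. Its first three moments
are $M_1$, $M_2-DM_1$ and $M_3-DM_2$. The Schwarz inequality gives
$(2\gamma-D)^2\leq\Omega_\Phi(q)-2\gamma D$, that is,
\[
(D-\gamma)^2+3\gamma^2\leq\Omega_\Phi(q).\qedhere
\]
\end{proof}

The convexity assumption can be removed.

\begin{lemma}\label{maxp}
Let $\kappa,\omega>0$. Suppose that every edge state $\Phi$ of excitation energy
at most $\kappa$ satisfies
\begin{equation}\label{hyp}
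2|q|\big(\langle T\rangle_\Phi/N\big)^{1/2}+|\Omega_\Phi(q)|^{1/2}\leq\omega .
\end{equation}
Then $\epsilon(p+q)\leq\epsilon(p)+\omega$ whenever $\epsilon(p)\leq\kappa$.
\end{lemma}

\begin{proof}
Call $p$ bad if $\epsilon(p)\leq\kappa$ and
$\epsilon(p+q)-\epsilon(p)>\omega$. An edge state of momentum $p$ satisfies
$|p|^2\leq N\langle T\rangle_\Phi$. By \eqref{hyp} and Lemma \ref{convex},
inequality \eqref{conv} therefore fails at a bad $p$, and so
$\epsilon(p)-\epsilon(p-q)>\omega$. This shows that $p-q$ is bad as well. By
induction $\epsilon(p-nq)<\epsilon(p)-n\omega$ for all $n\geq1$, which
contradicts $\epsilon\geq0$.
\end{proof}

\begin{lemma}\label{lip}
The function $\min(\epsilon,N)$ is Lipschitz on $\frac{2\pi}L\zz^d$, with a
constant independent of $L$. In particular, for large $L$ we have
$\epsilon(p)<N$ whenever $|p|\leq AL^{d-1}$.
\end{lemma}

\begin{proof}
Let $|q|=2\pi/L$. By \eqref{decay}, $|u_q|\leq C|q|^2w$. Lemma \ref{apriori}
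shows that \eqref{hyp} holds with $\kappa=N$ and $\omega=C|q|$. Now join any two
momenta by steps parallel to the axes. The last statement follows from
$\epsilon(0)=0$ and $N\geq L^d/A$.
\end{proof}

\section{Bogoliubov bound}\label{sec:bog}

In this section $v$ is as in Theorem \ref{weak} and the interaction is $v/\rho$.
We show that the frequency in Lemma \ref{maxp} is then close to $e_q$.

\begin{lemma}\label{bogo}
For every $\delta>0$ there exists $\eta>0$ such that for $\rho\geq\eta^{-1}$,
$L\geq1$ and all $q\neq0$, condition \eqref{hyp} holds with $\kappa=2\eta N$ and
$\omega=(1+\delta)e_q$.
\end{lemma}

\begin{proof}
Let $\eta\leq1$, let $\langle H\rangle_\Phi\leq E+2\eta N$, and put
$s_k:=N^{-2}\E|\varrho_k|^2$. Thus $s_0=1$. We have
\[
V=\frac1{2N}\sum_k\hat v(k)|\varrho_k|^2-\frac N{2\rho}v^L(0),\qquad
E\leq\frac12\hat v(0)N .
\]
Therefore
\begin{equation}\label{small}
\frac{\langle T\rangle_\Phi}N+\frac12\sum_{k\neq0}\hat v(k)s_k\leq C\eta .
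\end{equation}

We keep the notation $u_q$ for the function built from $v$. Since $u_q^L(0)=0$,
the last term of \eqref{omega} for the interaction $v/\rho$ equals
$2\sum_k\hat u_q(k)s_k$. With $\psi(k):=(qk)^2|q|^{-2}\hat v(k)$,
\[
\hat u_q(k)=\tfrac12\psi(k+q)+\tfrac12\psi(k-q)-\psi(k).
\]
In particular $\hat u_q(0)=|q|^2\hat v(q)$, and so
\begin{equation}\label{err}
|\Omega_\Phi(q)-e_q^2|\leq C\eta|q|^2+2\sum_{k\neq0}|\hat u_q(k)|s_k .
\end{equation}
Put $B(k_0):=\sum_{k\neq0}(1+|k-k_0|)^{-d-1}s_k$. Using Taylor's formula when
$|q|\leq1$, we get
\begin{equation}\label{err2}
\sum_{k\neq0}|\hat u_q(k)|s_k\leq C\min(1,|q|^2)\big(B(0)+B(q)+B(-q)\big).
\end{equation}

To estimate $B$, fix a nonzero Schwartz function $g\geq0$ such that
$\hat g\geq0$ has compact support. For every $k_0\in\rr^d$,
\[
\sum_k\hat g(k-k_0)|\varrho_k|^2
=L^d\sum_{i,j}(\e^{\i k_0\,\cdot}g)^L(x_i-x_j)
\leq L^d\sum_{i,j}g^L(x_i-x_j)=\sum_k\hat g(k)|\varrho_k|^2 .
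\]
By \eqref{small}, $\sum_k\hat g(k)s_k\leq C$. Since $\hat g(0)>0$, the sum of
$s_k$ over any unit ball is thus at most $C$. Hence $B\leq C$ everywhere. Let
$Q\geq1$ and $|k_0|\leq Q$. The terms of $B(k_0)$ with $|k|>2Q$ contribute at
most $C/Q$. The other terms contribute at most $C_Q\eta$, by \eqref{small} and
$\hat v>0$. We insert this bound in \eqref{err2} if $|q|\leq Q$, and the bound
$B\leq C$ if $|q|>Q$. In both cases \eqref{err} gives
\[
|\Omega_\Phi(q)-e_q^2|\leq\big(C/Q+C_Q\eta\big)|q|^2 .
\]
Finally, $e_q\geq c|q|$ with $c>0$. Choose first $Q$ large and then $\eta$
small, and use \eqref{small} for the first term of \eqref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
We may assume $\delta\leq1$ and $q\neq0$. Write $q=k_1+\dots+k_n$ with
$k_i\neq0$ and $\sum_ie_{k_i}=\epsilon_\Bog^L(q)$. Add the momenta $k_i$ to $p$
one at a time, using Lemmas \ref{maxp} and \ref{bogo}. The intermediate
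excitation energies never exceed $\epsilon(p)+2\epsilon_\Bog^L(q)\leq2\eta N$.
\end{proof}

\section{Extended space}\label{sec:ext}

We return to the Hamiltonian \eqref{ham}. Let $k\in\rr^d$, let $R$ be given by
\eqref{ring}, and assume $10\leq R\leq L/10$. Write $x=tk/|k|+y$ with
$y\perp k$. The vortex ring will sit on the sphere $\Sigma:=\{t=0,\ |y|=R\}$,
which is a pair of points if $d=2$. Fix a smooth radial function $\zeta$ equal
to $1$ for $|x|\leq2$ and to $0$ for $|x|\geq3$, and set
\[
\theta(x):=\zeta(x/R)\arg(|y|-R-\i t),\qquad\arg\in\,]-\pi,\pi].
\]
We regard $\theta$ as a function on $\Lambda$. It jumps by $-2\pi$ across the
disc $\{t=0,\ |y|<R\}$, so $\e^{\i\theta}$ is locally Lipschitz outside
$\Sigma$. By $\nabla\theta$ we mean the gradient away from the disc. Its length
is $1/\dist(x,\Sigma)$ for $|x|\leq2R$, and at most $C/R$ elsewhere. Because of
the jump, $\rho\int\nabla\theta=k$.

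Introduce the core $\cT:=\{x:\dist(x,\Sigma)\leq4\}$ and the vector field
$U:=(1-\one_\cT)\nabla\theta$. For $s\leq R/2$ the surface $\dist(x,\Sigma)=s$
has area $2\pi s|S^{d-2}|R^{d-2}(1+O(s/R))$. Therefore
\begin{equation}\label{geom}
\begin{gathered}
|\cT|+\int_\cT|\nabla\theta|\leq CR^{d-2},\qquad\int|U|\leq CR^{d-1},\\
\rho\int|U|^2\leq E_\ring(k)+CR^{d-2}.
\end{gathered}
\end{equation}

The factor $\prod_j\e^{\i\theta(x_j)}$ has infinite kinetic energy. The usual
remedy is to replace $\e^{\i\theta}$ by
\[
G(x):=\e^{\i\theta(x)}\min\big(1,\dist(x,\Sigma)\big),
\]
which satisfies $|\nabla G|\leq C$. However, multiplication by $\prod_jG(x_j)$
changes the distribution of the particles in a way that we cannot control. We
will use a vector valued factor of norm one instead.

Let $Z$ be a maximal subset of $\Sigma$ whose points are at mutual distances at
least $1$. For $z\in Z$ choose $1$-Lipschitz functions $\chi_z,\tilde\chi_z$
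with
\[
\one_{\{|x-z|\leq2\}}\leq\chi_z\leq\one_{\{|x-z|\leq3\}}\leq\tilde\chi_z
\leq\one_{\{|x-z|\leq4\}} .
\]
At any point at most $m:=9^d$ of the functions $\tilde\chi_z$ are nonzero. If
$|G(x)|<1$, then $|x-z|\leq2$ for some $z\in Z$. Put
\[
n_z(X):=1+\sum_j\tilde\chi_z(x_j),\qquad
\gamma_z(X):=\frac1{2m\sqrt{n_z(X)}} .
\]

Let $\cF$ be the bosonic Fock space over $l^2(Z)$, with vacuum $|0\rangle$ and
creation operators $b_z^\dagger$. The {\em extended space} is $\cH\otimes\cF$.
For each $X$ we define mutually commuting operators on $\cF$ by
\[
A_j(X):=G(x_j)+\sum_{z\in Z}\chi_z(x_j)\gamma_z(X)b_z^\dagger,
\qquad j=1,\dots,N,
\]
and we set
\begin{equation}\label{F}
\Xi(X):=\prod_{j=1}^NA_j(X)|0\rangle,\qquad F(X):=\frac{\Xi(X)}{\|\Xi(X)\|}.
\end{equation}
Each $A_j$ is a nonzero polynomial in the creation operators, so $\Xi(X)\neq0$.
The function $F$ is symmetric and Lipschitz.

\begin{lemma}\label{core}
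Let $\nu_j:=\#\{i:|x_i-x_j|\leq6\}$. For almost every $X$,
\[
\nabla_jF=\i U(x_j)F\quad\hbox{if }x_j\notin\cT,\qquad
\|\nabla_jF\|^2\leq C\nu_j\quad\hbox{if }x_j\in\cT.
\]
\end{lemma}

\begin{proof}
For $x_j\notin\cT$ the vector $\Xi$ depends on $x_j$ only through the factor
$\e^{\i\theta(x_j)}$. This gives the first statement.

Let $\Xi_j$ be defined as $\Xi$, with the factor $A_j$ omitted. Both $\Xi$ and
$\Xi_j$ contain at most $n_z-1$ quanta in the mode $z$. Hence
\begin{equation}\label{quanta}
\|\gamma_zb_z^\dagger\Xi_j\|\leq\frac1{2m}\|\Xi_j\|,\qquad
\|b_z^\dagger b_z\Xi\|\leq n_z\|\Xi\|.
\end{equation}
If $|G(x_j)|=1$, this implies $\|\Xi\|=\|A_j\Xi_j\|\geq\frac12\|\Xi_j\|$.
Otherwise there is $z$ with $|x_j-z|\leq2$. Then $\chi_z(x_j)=1$,
$n_z\leq2\nu_j$, and
\[
A_j^\dagger A_j\geq[A_j^\dagger,A_j]
=\sum_{z'}\chi_{z'}(x_j)^2\gamma_{z'}^2\geq\gamma_z^2 .
\]
In both cases
\begin{equation}\label{division}
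\|\Xi_j\|\leq C\sqrt{\nu_j}\,\|\Xi\|.
\end{equation}

The vector $\Xi$ depends on $\gamma_z$ only through $\gamma_zb_z^\dagger$, so
$\gamma_z\partial_{\gamma_z}\Xi=b_z^\dagger b_z\Xi$. Therefore
\[
\nabla_j\Xi=\Big(\nabla G(x_j)+\sum_z\nabla\chi_z(x_j)\gamma_zb_z^\dagger\Big)
\Xi_j-\sum_z\frac{\nabla\tilde\chi_z(x_j)}{2n_z}\,b_z^\dagger b_z\Xi .
\]
By \eqref{quanta}, $\|\nabla_j\Xi\|\leq C(\|\Xi_j\|+\|\Xi\|)$. It remains to use
\eqref{division} and $\|\nabla_jF\|\leq\|\nabla_j\Xi\|/\|\Xi\|$.
\end{proof}

\begin{lemma}\label{trial}
Let $\Phi$ be an edge state of momentum $p$, where $\epsilon(p)\leq N$ and
$|p|\leq A'L^{d-1}$. Then, with constants that may depend on $A'$,
\begin{align}
\langle H\rangle_{\Phi F}-\langle H\rangle_\Phi&\leq E_\ring(k)+CR^{d-2},
\label{t1}\\
\big|\langle P\rangle_{\Phi F}-p-k\big|&\leq CR^{d-2},\label{t2}\\
\big(\E\|PF\|^{4/3}\big)^{3/4}&\leq C|k|.\label{t3}
\end{align}
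\end{lemma}

\begin{proof}
We have $\sum_j\nu_j\leq CW$. By \eqref{transl} and Lemma \ref{apriori},
\begin{equation}\label{incore}
\sum_j\int\one_\cT(x_j)\big(\nu_j|\Phi|^2+|\nabla_j\Phi|^2\big)\d X
\leq\frac{C|\cT|}{L^d}\langle W+T\rangle_\Phi\leq CR^{d-2}.
\end{equation}
Since $\|F\|=1$, the potential energy is the same in $\Phi F$ and in $\Phi$, and
$a_j:=-\i\langle F|\nabla_jF\rangle$ is real. Thus
\[
\langle H\rangle_{\Phi F}-\langle H\rangle_\Phi
=\sum_j\int\Big(\|\nabla_jF\|^2|\Phi|^2
+2a_j\cdot\operatorname{Im}\overline\Phi\nabla_j\Phi\Big)\d X .
\]
By Lemma \ref{core} and \eqref{incore}, the regions $x_j\in\cT$ contribute at
most $CR^{d-2}$. For $x_j\notin\cT$ we have $a_j=U(x_j)$, and by \eqref{transl}
these regions contribute
\[
\rho\int|U|^2+2L^{-d}\,p\cdot\int U .
\]
The last term is at most $CR^{d-1}/L\leq CR^{d-2}$. Together with \eqref{geom}
this proves \eqref{t1}. In the same way
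\[
\langle P\rangle_{\Phi F}-p=\E\sum_ja_j=\rho\int U+O(R^{d-2})=k+O(R^{d-2}).
\]

To prove \eqref{t3}, let $n(x)$ be the number of particles within distance $7$
of $x$. By translation invariance,
$\E\,n(x)^2\leq CL^{-d}\langle W\rangle_\Phi\leq C$. Put
\[
h(x):=\one_{\{|x|\leq3R+1\}}\big(1+\dist(x,\Sigma)\big)^{-1}.
\]
Lemma \ref{core} gives $\|\nabla_jF\|\leq Ch(x)n(x)^{1/2}$ whenever
$|x-x_j|\leq1$. We average over such $x$ and sum over $j$, obtaining
\[
\|PF\|\leq C\int h(x)n(x)^{3/2}\d x .
\]
By Minkowski's inequality the left side of \eqref{t3} is at most
$C\int h\leq CR^{d-1}$.
\end{proof}

\section{Upper bound at large momenta}\label{sec:large}

In this section we prove Theorem \ref{main}. Fix a momentum $p'$ with
$|p'|\leq AL^{d-1}$ and a constant $K>0$. Let $p_*$ be a minimizer of
\begin{equation}\label{penal}
\tfrac{2\pi}L\zz^d\ni p\mapsto\epsilon(p)+K\phi(|p'-p|),
\end{equation}
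and let $\Phi$ be an edge state of momentum $p_*$. We will show that for
suitable $K$ the difference $q:=p'-p_*$ is bounded.

\begin{lemma}\label{pen}
For large $L$ we have $\epsilon(p_*)<N$ and $|p_*|\leq A'L^{d-1}$, where $A'$
depends only on $A$ and $d$. Moreover, for every $F$ of the form \eqref{F},
\begin{equation}\label{gain}
K\Big(\phi(|q|)-\phi\big(\langle|P-p'|\rangle_{\Phi F}\big)\Big)
\leq\langle H\rangle_{\Phi F}-\langle H\rangle_\Phi .
\end{equation}
\end{lemma}

\begin{proof}
By minimality and Lemma \ref{lip}, $\epsilon(p_*)\leq\epsilon(p')<N$. Suppose
that a component of $p_*$ exceeds $|p'|+2\pi N/L$ in absolute value. Moving it
towards $0$ by $2\pi N/L$ decreases both terms of \eqref{penal}, by
\eqref{boost}. This is impossible, which bounds $p_*$.

By minimality and \eqref{varia},
\[
\epsilon(p_*)+K\phi(|q|)\leq\epsilon(P)+K\phi(|P-p'|)\leq H-E+K\phi(|P-p'|).
\]
Take the expectation in $\Phi F$ and apply Jensen's inequality to the concave
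function $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
We use a ring of momentum $k=\tau q$, where $\tau>0$ is a small constant. Since
$|q|\leq CL^{d-1}$, its radius satisfies $R\leq L/10$ if $\tau$ is small enough.
For all $\xi\in\rr^d$,
\[
|q-\xi|-|q|+\frac{q\xi}{|q|}\leq\min\Big(\frac{|\xi|^2}{2|q|},2|\xi|\Big)
\leq2|q|^{-1/4}|\xi|^{5/4}.
\]
We apply this to $\xi=P-p_*$. Lemma \ref{moment} and \eqref{t3} give
$\langle|P-p_*|^{5/4}\rangle_{\Phi F}\leq C(\tau|q|)^{5/4}$. Using also
\eqref{t2}, we obtain for $R\geq10$
\[
\langle|P-p'|\rangle_{\Phi F}\leq\big(1-\tau+C\tau^{5/4}+C\tau/R\big)|q| .
\]
We fix $\tau$ so small, and then $s_0\geq2$ so large, that for $|q|\geq s_0$ we
have $R\geq10$ and the right side is at most $(1-\tau/2)|q|$. These choices do
not depend on $K$, $L$ or $p'$.

Suppose that $|q|\geq s_0$. Then \eqref{gain}, the concavity of $\phi$ and
\eqref{t1} yield
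\[
\tfrac12K\tau|q|\phi'(|q|)\leq CR^{d-2}\log R\leq C_1|q|\phi'(|q|).
\]
This is false for $K:=4C_1/\tau$. With this $K$ we therefore have $|q|<s_0$.
Lemma \ref{lip} and the minimality of $p_*$ now give, for every $p$,
\[
\epsilon(p')\leq\epsilon(p_*)+Cs_0\leq\epsilon(p)+K\phi(|p'-p|)+Cs_0 .
\]
Exchanging $p$ and $p'$, we get \eqref{modulus} for $|p-p'|\geq2$. For
$|p-p'|\leq2$ it follows from Lemma \ref{lip}.
\end{proof}

To obtain the constant in part (2) we have to reach $p'$ with essentially one
ring. This requires the density to be nearly constant on large scales.

\begin{lemma}\label{lln}
Suppose that $\fe$ is not affine in any neighborhood of $\rho$, and let
$\eta>0$. There exist $\ell_0$, $L_1$ and $\eta'>0$ with the following property.
If $L\geq L_1$ and $\Phi$ is an edge state of excitation energy at most
$\eta'N$, then for some probability density $g$ supported in
$\{|x|\leq\ell_0\}$ and all $x$,
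\begin{equation}\label{llneq}
\E\Big|\sum_jg(x_j-x)-\rho\Big|\leq\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let $E^{\rm D}(n,\ell)$ be the ground state energy of $n$ particles in a cube of
side $\ell$ with Dirichlet boundary conditions. We use the existence of the
thermodynamic limit for stable tempered potentials \cite[Sect.~3.5]{Ru}:
$\ell^{-d}E^{\rm D}(n,\ell)\to\fe(r)$ whenever $\ell\to\infty$ and
$n/\ell^d\to r\geq0$, and $\fe$ is convex and continuous. A Dirichlet state in a
cube of side $(1-\gamma)L$ is a trial state for $H$, and its interaction with
its periodic images is $O(N^2(\gamma L)^{-d-2\alpha})$. Letting $L\to\infty$ and
then $\gamma\to0$, we get $E\leq L^d(\fe(\rho)+o(1))$.

Let $L/\ell$ be an integer. Choose $\chi\geq0$ with
$\sum_{z\in\ell\zz^d}\chi(x-z)^2=1$ and $|\nabla\chi|\leq C\ell^{-1/2}$,
supported in the centered cube of side $\ell_+:=\ell+\sqrt\ell$. Put
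$g:=\ell^{-d}\chi^2$. It suffices to show that the left side of \eqref{llneq}
tends to $0$ along every sequence with $\ell\to\infty$, $L/\ell\to\infty$ and
$\langle H\rangle_\Phi\leq E+o(N)$. By translation invariance we may take $x=0$.

Given $X$, assign the particles independently to the points
$z\in\ell\zz^d/L\zz^d$, with probabilities $\chi(x_j-z)^2$. Let $n$ be the number
assigned to $z=0$. For an assignment $\mathbf z=(z_1,\dots,z_N)$ put
$\chi_{\mathbf z}:=\prod_j\chi(x_j-z_j)$. The IMS formula gives
\[
\sum_{\mathbf z}\langle\chi_{\mathbf z}\Phi|H\chi_{\mathbf z}\Phi\rangle
\leq\langle H\rangle_\Phi+CN/\ell .
\]
On the left side we keep only the interactions within a single cube. A term
$v(y)$, where $y\in x_i-x_j+L\zz^d$, can be dropped only if $x_i$ lies within
$C(\sqrt\ell+|y|)$ of a wall between cubes. By translation invariance the total
error is at most
\[
C\langle W\rangle_\Phi\,\sup_y\frac{|v(y)|}{w(y)}
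\min\Big(1,\frac{\sqrt\ell+|y|}\ell\Big)=o(N).
\]
Hence, with the expectation now including the random assignment,
\[
\E\,\ell^{-d}E^{\rm D}(n,\ell_+)\leq\fe(\rho)+o(1).
\]

The variable $n/\ell^d$ has mean $\rho$ and, by Lemma \ref{apriori}, a bounded
second moment. Let $r$ be any subsequential limit in distribution. Then
$\E r=\rho$. Since $E^{\rm D}(n,\ell_+)\geq-bn$, Fatou's lemma gives
$\E\,\fe(r)\leq\fe(\rho)$. So Jensen's inequality is an equality, and our
assumption on $\fe$ forces $r=\rho$. Thus $\E|n/\ell^d-\rho|\to0$. Finally,
$\sum_jg(x_j)$ is the conditional expectation of $n/\ell^d$ given $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Put $\beta:=\frac{d-2}{d-1}>0$. As $|q|\to\infty$, the ratio
$E_\ring(q)/\phi(|q|)$ tends to a constant $K_0>0$, and
$\phi(\tau|q|)/\phi(|q|)\to\tau^\beta$ for every $\tau>0$. Take $K>K_0$ and
$p'=p_L$ in \eqref{penal}. Comparison with $p=0$ gives
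\[
\epsilon(p_*)+K\phi(|q|)\leq K\phi(|p_L|).
\]
Hence $q$ and $\epsilon(p_*)$ stay bounded as $L\to\infty$. For any fixed
$\eta>0$, Lemma \ref{lln} therefore applies to $\Phi$ when $L$ is large.

This time we use a ring of momentum $q$. By \eqref{llneq},
\[
\E\Big|\sum_jU(x_j)-\rho\int U\Big|\leq\rho\|U-U*g\|_1+\eta\|U\|_1 .
\]
Up to a rotation, $\nabla\theta(x)=R^{-1}f(x/R)$ for a fixed integrable $f$.
Translations are continuous in $L^1$, so \eqref{geom} gives
$\|U-U*g\|_1=o(R^{d-1})$ as $R\to\infty$ at fixed $\ell_0$. Combining this with
Lemma \ref{core} and \eqref{incore}, we see that $D:=\|(P-q)F\|$ satisfies
$\E D\leq C\eta|q|$ once $|q|$ exceeds a threshold depending on $\eta$. By
\eqref{t3} and H\"older's inequality,
$(\E D^{8/7})^{7/8}\leq C\sqrt\eta\,|q|$. Lemma \ref{moment} now gives
\[
\langle|P-p'|\rangle_{\Phi F}\leq C_2\sqrt\eta\,|q| .
\]
From \eqref{gain} and \eqref{t1} we obtain
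\[
K\big(\phi(|q|)-\phi(C_2\sqrt\eta\,|q|)\big)\leq E_\ring(q)+CR^{d-2}.
\]
Choose $\eta$ so that $K\big(1-(C_2\sqrt\eta)^\beta\big)>K_0$. Then the last
inequality fails for $|q|\geq s_1$, where $s_1$ depends on $K$ but not on the
limit momentum $k$. Thus $|q|<s_1$ for large $L$, and by Lemma \ref{lip}
\[
\limsup_{N\to\infty}\epsilon(p_L)\leq K\phi(|k|)+Cs_1 .
\]
The theorem follows on taking $K=(1+\delta/2)K_0$ and $|k|$ large.
\end{proof}

\appendix
\section{Proof of Corollary \ref{coro}}

Fix $\rho$ and $k$. By \eqref{modulus}, for large $L$ the values
$\epsilon_N^L(p)$ with $|p-k|<\delta$ differ from one another by at most
$C\delta$. Hence
\[
\epsilon^\rho(k)=\liminf_{N\to\infty}\epsilon_N^L(p_L)
\quad\hbox{for every sequence }p_L\to k .
\]
Applying \eqref{modulus} once more, we get
$|\epsilon^\rho(k)-\epsilon^\rho(k')|\leq C\phi(|k-k'|)$. Since
$\phi(s)\leq Cs$, this proves (1). Since $\epsilon^\rho(0)=0$ and
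$\phi(s)/s\to0$ as $s\to\infty$, it also proves (2).

For (3), let $\rho\geq\eta^{-1}$ with $\eta$ from Theorem \ref{weak}, and let
$k=k_1+\dots+k_n$. Choose lattice momenta $k_{i,L}\to k_i$ and put
$q_L:=\sum_ik_{i,L}$. Then
$\limsup\epsilon_\Bog^L(q_L)\leq\sum_ie_{k_i}$. For large $N$, Theorem
\ref{weak} applies with $p=0$ and $q=q_L$, and it gives
$\epsilon^\rho(k)\leq(1+\delta)\sum_ie_{k_i}$. We conclude by taking the infimum
over all decompositions of $k$. \qed

\end{document}
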